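# Strong endpoint estimates for derivatives of weak solutions of the hypodissipative and classical Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kwon and Ożański proved that suitable weak solutions of the 3D Navier–Stokes equations with dissipation $(-\Delta)^s$, $\frac34<s<1$, satisfy $\nabla^nu\in L^{p,\infty}_{\rm loc}$ for $p=\frac{6s-2}{n+2s-1}$ and $n=1,2$. We replace weak $L^p$ by $L^p$, for derivatives of every order. When $p\ge1$ we need no energy inequality, and the result holds in every dimension and for $\frac13<s\le1$. In particular, every Leray–Hopf solution of the classical equations satisfies $\nabla^2u\in L^{4/3}_{\rm loc}$ and $\nabla^3u\in L^1_{\rm loc}$. These are the endpoints left open by Choi–Vasseur and Vasseur–Yang.

## 1. Introduction

Let $\Lambda=(-\Delta)^{1/2}$ and $\Omega=\mathbb R^d\times(0,T)$, with $T\le\infty$. We consider
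$$\partial_tu+u\cdot\nabla u+\Lambda^{2s}u+\nabla\pi=0,\qquad \operatorname{div}u=0\qquad\text{in }\Omega. \tag{1.1}$$

A *weak solution* is a distributional solution $u\in L^\infty_tL^2_x$, with $\pi=(-\Delta)^{-1}\operatorname{div}\operatorname{div}(u\otimes u)$, such that
$$\mathcal D:=\int_0^T\|\Lambda^su\|_2^2\,dt<\infty .$$
We use the representative that is weakly continuous in $L^2$, and write $u_0=u(0)$. Leray–Hopf solutions are weak solutions with $2\mathcal D\le\|u_0\|_2^2$.

For $d=3$ and $\frac34<s\le1$, a weak solution is *suitable* if, for all $0\le\phi\in C_c^\infty(\Omega)$,
$$\frac12\frac d{dt}\int|u|^2\phi+\langle\Lambda^{2s}u,\phi u\rangle\le\frac12\int|u|^2(\partial_t+u\cdot\nabla)\phi+\int\pi\,u\cdot\nabla\phi \tag{1.2}$$
in the sense of distributions in $t$. For $s=1$ this is the local energy inequality of [CKN].

For $s<1$, solutions that are suitable in the sense of [TY, KO] satisfy (1.2). Indeed, their inequality is stated for the Caffarelli–Silvestre extension $u^*$. Take in it the test function $\xi=\phi(x,t)\eta(y)$, with $\eta=1$ near $0$, and use $\overline C_s\int y^{1-2s}\overline\nabla u^*:\overline\nabla(\xi u^*)=\langle\Lambda^{2s}u,\phi u\rangle$.

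We write $\partial^\sigma$ for any fixed Fourier multiplier whose symbol is smooth away from $0$ and homogeneous of degree $\sigma$. Examples are $\Lambda^\sigma$ and, for $\sigma=n$, the operator $\nabla^n$. Throughout,
$$p=\frac{6s-2}{\sigma+2s-1}.$$
This is the exponent for which $\iint|\partial^\sigma u|^p$ scales like the energy.

### Previous results ($d=3$)

**The case $\frac34<s<1$.** The main a priori estimate of Kwon and Ożański [KO, Theorem 1.2] states that, for suitable solutions, $n\in\{1,2\}$ and bounded open $K$,
$$\|\nabla^nu\|^p_{L^{p,\infty}(t_0,T;L^{p,\infty}(K))}\le C\big(\|u_0\|_2^2+|K|\,t_0^{-(2-1/s)}\big). \tag{1.3}$$
To my knowledge this has not been improved. The later estimates of [BG, WWWZ] are of a different type: they are in $L^r_tL^2_x$ with a smaller time exponent, and need $s>\frac56$.

**The case $s=1$.** Constantin [C] obtained $\nabla^2u\in L^{4/3-\varepsilon}$, and Lions [L] obtained $\nabla^2u\in L^{4/3,\infty}$. Following Vasseur [V], Choi and Vasseur [CV] bounded derivatives of order $\sigma$ in $L^{4/(\sigma+1),\infty}_{\rm loc}$. Their result covers smooth solutions and, for $\sigma<3$, certain suitable solutions.

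The best known bounds are due to Vasseur and Yang [VY]. For suitable solutions they prove $\nabla^2u\in L^{4/3,q}_{\rm loc}$ for every $q>\frac43$. For smooth solutions and $f=|\nabla^n\operatorname{curl}u|^{4/(n+2)}$, they bound $f\mathbf 1_{\{f>Ct^{-2}\}}$ in $L^{1,q}$ for every $q>1$. They point out that the endpoint $q=1$ is missing. Yang [Y] proved further estimates of weak type.

### New results

**Theorem 1.** *Let $d\ge2$, $\frac13<s\le1$ and $s<\sigma\le4s-1$, so that $1\le p<2$. Let $u$ be any weak solution.*

*(i) The distribution $\partial^\sigma u$ is locally integrable in $\Omega$, and for every $\kappa>0$*
$$\iint_\Omega\Big(|\partial^\sigma u|^p-\kappa\,t^{-(3-1/s)}\Big)_+\,dx\,dt\le C_\kappa\,\mathcal D. \tag{1.4}$$

*(ii) If $u_0\in\dot B^{2s-1}_{1,1}$, then*
$$\int_0^T\|u(t)\|_{\dot B^{4s-1}_{1,1}}\,dt+\iint_\Omega|\partial^\sigma u|^p\,dx\,dt\le C\big(\|u_0\|_{\dot B^{2s-1}_{1,1}}+\mathcal D\big). \tag{1.5}$$

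**Theorem 2.** *Let $d=3$, $\frac34<s\le1$, and let $\sigma>s$ be arbitrary. Let $u$ be a suitable weak solution. For almost every $(x,t)$, the distribution $\partial^\sigma u(\cdot,t)$ is a continuous function near $x$. Its values satisfy (1.4) for every $\kappa>0$.*

The constants do not depend on $u$ or $T$. The theorems have the following consequences.

1. For every solution considered in [KO], every $n\ge1$ and every measurable $K$,
$$\int_{t_0}^T\!\!\int_K|\nabla^nu|^p\,dx\,dt\le C\|u_0\|_2^2+|K|\,t_0^{-(2-1/s)}.$$
This is (1.3) with the strong norm and with no restriction on $n$. It holds for all Leray–Hopf solutions, in every dimension, if $n=1$ and $\frac12<s<1$, or if $n=2$ and $\frac34\le s\le1$.

2. For $s=1$, every Leray–Hopf solution satisfies
$$\nabla^2u\in L^{4/3}_{\rm loc}(\Omega),\qquad\nabla^3u\in L^1_{\rm loc}(\Omega).$$
If $u_0\in\dot B^1_{1,1}$, for example if $u_0$ is a Schwartz function, both inclusions hold globally on $\Omega$.

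3. The estimate of [VY] holds at the endpoint $q=1$, for all orders, and for the velocity as well as the vorticity.

### Method

As in [V, CV, VY, KO], we follow trajectories of the mollified velocity. Those papers require the local dissipation to be small at a given scale. The set where this fails can be estimated for each scale, but the estimates cannot be summed over scales.

We subtract the *affine* part of the velocity instead of its mean. The remainder is square summable over scales, as in Dorronsoro's theorem [D]. We remove the transport by the affine part exactly, by letting the frequency cutoff move with it, as for Kelvin waves [CC]. The gradient of the affine part is then needed only in $L^1$ in time, and this condition is also summable over scales. That subquadratic quantities would lead to strong estimates was observed in [VY].

## 2. Preliminaries

By monotone convergence we may assume $T<\infty$. Put
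$$\alpha=2s-1,\qquad\beta=\sigma+\alpha,\qquad\gamma=6s-2,\qquad\delta_j=2^{-2sj}.$$
Then $p=\gamma/\beta$, $\beta>\gamma/2>0$, $\gamma-2\alpha=2s$ and $\gamma/2s=3-1/s$.

Fix a radial $\varphi\in C_c^\infty(B_2)$ with $\varphi=1$ on $B_1$. With $D=-i\nabla$, let $S_j=\varphi(2^{-j}D)$ and $\Delta_j=S_j-S_{j-1}$. Thus $\|f\|_{\dot B^a_{1,1}}=\sum_{j\in\mathbb Z}2^{ja}\|\Delta_jf\|_1$.

Fix an integer $N\ge d$ and set $\rho_0(y)=(1+|y|^2)^{-N}$. Constants $C,c>0$ may depend on $d,s,N$ and $\partial^\sigma$. Dependence on other parameters is shown by a subscript.

### 2.1. Weighted estimates

**Lemma 3.** *Let $\varrho$ be a translate of $\rho_0$ or of $\rho_0^2$.*

*(a) If $|\partial^\nu\psi(\xi)|\lesssim_\nu\langle\xi\rangle^{-|\nu|}$ for all multi-indices $\nu$, then $\|\varrho\,\psi(D)f\|_q\lesssim\|\varrho f\|_q$ for $1<q<\infty$.*

*(b) If $\lambda\ge1$, $\psi$ is supported in $\{|\xi|\le\lambda\}$ and $|\partial^\nu\psi|\lesssim_\nu\lambda^{-|\nu|}$, then*
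$$\|\varrho\,\psi(D)f\|_{q_2}\lesssim\lambda^{d/q_1-d/q_2}\|\varrho f\|_{q_1},\qquad1\le q_1\le q_2\le\infty.$$

*(c) If $\lambda$ is sufficiently large and $z\in H^s$ has Fourier support in $\{|\xi|\ge\lambda\}$, then*
$$\langle\Lambda^{2s}z,\varrho^2z\rangle\ge c\|\varrho z\|_{H^s}^2+c\lambda^{2s}\|\varrho z\|_2^2 .$$

*Proof.* Since $1/\varrho$ is a polynomial, Leibniz's formula gives the finite sum
$$\varrho\,\psi(D)f=\sum_\nu c_\nu\,(\partial^\nu\psi)(D)(\varrho f),\qquad c_\nu=\frac{\varrho\,D^\nu(1/\varrho)}{\nu!}. \tag{2.1}$$
The functions $c_\nu$ are bounded, and $c_0=1$. So (a) follows from Mikhlin's theorem, and (b) from Young's inequality.

For (c), let $\psi$ be smooth and positive, and equal to $|\xi|^{2s}$ for $|\xi|\ge1$. For $\nu\ne0$ we have $|\partial^\nu\psi|\lesssim\langle\xi\rangle^{2s-1}\le\langle\xi\rangle^s$. Hence (2.1) gives
$$\langle\Lambda^{2s}z,\varrho^2z\rangle\ge c\|\varrho z\|_{H^s}^2-C\|\varrho z\|_{H^s}\|\varrho z\|_2 .$$
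Next apply (2.1) to $z=(1-\varphi(4D/\lambda))z$. All the symbols that occur are uniformly bounded and supported in $\{|\xi|\ge\lambda/4\}$. Therefore $\|\varrho z\|_2\le C\lambda^{-s}\|\varrho z\|_{H^s}$. The two inequalities imply (c). ∎

### 2.2. Quantities that are summable over scales

Let $v_j=S_ju$. By (1.1), $v_j\in W^{1,\infty}_tH^k_x$ for every $k$. Let $X_j(\tau;x,t)$ be the flow of $v_j$, with $X_j(t;x,t)=x$. It preserves Lebesgue measure. For $f\ge0$ define
$$[f]_j(x,t)=\frac1{\delta_j}\int_{(t-\delta_j)_+}^tf\big(X_j(\tau;x,t),\tau\big)\,d\tau .$$
By Fubini's theorem,
$$\iint_\Omega[f]_j\le\iint_\Omega f. \tag{2.2}$$

Define the following functions of $(x,t)$, using the operator norm for matrices:
$$a_j=2^{-j\alpha}|\Delta_ju|,\qquad\mathcal A_j=\big[\delta_j|\nabla v_j|\big]_j,$$
$$R_j^{(q)}=2^{-2j\alpha}\Big\|\rho_0(y)\Big(u(x+2^{-j}y,t)-v_j(x,t)-2^{-j}(y\cdot\nabla)v_j(x,t)\Big)\Big\|_{L^q_y}^2 .$$
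The symmetry $u\mapsto2^{-j\alpha}u(2^{-j}x,\delta_jt)$ of (1.1) turns these quantities at level $j+k$ into the same quantities at level $k$.

**Lemma 4.** *Every weak solution satisfies*
$$\sum_{j\in\mathbb Z}2^{j\gamma}\iint_\Omega\Big(a_j^2+R_j^{(2)}+\mathbf 1_{\{\mathcal A_j>1/4\}}\Big)\le C\mathcal D .$$
*If $d=3$ and $s>\frac34$, then also $\sum_j2^{j\gamma}\iint_\Omega R_j^{(4)}\le C\mathcal D$.*

*Proof.* The bound for $a_j^2$ is Plancherel's theorem, since $\gamma-2\alpha=2s$.

For $R_j^{(q)}$, take $\vartheta=0$ if $q=2$, and $\vartheta=\frac34$ if $q=4$ and $d=3$. Then $H^\vartheta\subset L^q$ and $\vartheta<s$. Put
$$h_\xi(y)=\rho_0(y)\big(e^{i\xi\cdot y}-\varphi(\xi)(1+i\xi\cdot y)\big).$$
We have $\|h_\xi\|_{H^\vartheta}\le C\min(|\xi|^2,|\xi|^\vartheta)$; for $|\xi|\le1$ this follows from Taylor's formula. The Sobolev embedding in $y$ and Plancherel's theorem in $x$ give
$$\sum_j2^{j\gamma}\int R_j^{(q)}dx\le C\int\sum_j2^{2sj}\min\big(|2^{-j}\xi|^4,|2^{-j}\xi|^{2\vartheta}\big)|\hat u|^2\,d\xi\le C\|\Lambda^su\|_2^2 .$$

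Finally let $b_j=\delta_j|\nabla v_j|$. If $\mathcal A_j>\frac14$, then $[b_j\mathbf 1_{\{b_j>1/8\}}]_j>\frac18$. By (2.2),
$$\sum_j2^{j\gamma}\big|\{\mathcal A_j>\tfrac14\}\big|\le8\iint_\Omega\sum_j2^{j\gamma}b_j\mathbf 1_{\{b_j>1/8\}} .$$
If $s<1$, the right side is at most $64\sum_j2^{j(2s-2)}\iint|\nabla S_ju|^2\le C\mathcal D$, by Plancherel's theorem.

If $s=1$, we use $|\nabla v_j|\le H:=C\mathcal M(\nabla u)$, where $\mathcal M$ is the Hardy–Littlewood maximal operator in $x$. The integrand is at most $\sum_{4^j<8H}4^jH\le CH^2$, and $\iint H^2\le C\mathcal D$. ∎

### 2.3. Low frequencies

Let $\Phi=\rho_0^2/\int\rho_0^2$, $\Phi_j=2^{jd}\Phi(2^j\cdot)$ and $\bar a_j=\Phi_j*a_j$. The function $\partial^\sigma\Delta_ju$ is the convolution of $2^{j\sigma}\Delta_ju$ with a rescaled Schwartz function, so
$$|\partial^\sigma\Delta_ju|\le C2^{j\beta}\bar a_j. \tag{2.3}$$
Suppose that $F\ge\sum_j2^{j\gamma}\bar a_j^2$ at some point. Since $\beta>\gamma/2$, at that point
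$$\sum_{2^j\le\lambda}|\partial^\sigma\Delta_ju|\le C\lambda^{\beta-\gamma/2}F^{1/2}\qquad\text{for all }\lambda>0. \tag{2.4}$$
We will prove the $L^p$ estimates for
$$G=\sum_{j\in\mathbb Z}|\partial^\sigma\Delta_ju| .$$

## 3. An energy estimate along an affine flow

In this section we work at level $j=0$. Fix $(x_0,t_0)\in\Omega$ with
$$\mathcal A_0(x_0,t_0)\le\tfrac12 .$$
For $(t_0-1)_+\le t\le t_0$, put
$$v=S_0u,\qquad w=u-v,\qquad X(t)=X_0(t;x_0,t_0),\qquad A_{ik}(t)=\partial_kv^i(X(t),t),$$
$$\ell(x,t)=\dot X(t)+A(t)(x-X(t)),\qquad r=u-\ell,\qquad\rho(x,t)=\rho_0(x-X(t)).$$
The fields $\ell$ and $r$ are divergence free, $\int|A|\,dt\le\frac12$, and $\|\rho r\|_q^2=R_0^{(q)}(X(t),t)$. Also
$$|\nabla\rho^4|\le C\rho^4,\qquad|(\partial_t+\ell\cdot\nabla)\rho^4|=|A(x-X)\cdot\nabla\rho^4|\le C|A|\rho^4. \tag{3.1}$$

Let $\dot M=AM$ with $M(t_0)=I$. Then $\det M=1$ and $|M^{\pm1}|\le e^{1/2}<2$. Let $m\ge6$ be a large integer and $\mu=2^m$. Define
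$$Z(t)=\chi\big(M(t)^{\top}D\big),\qquad z=Zu,\qquad E(t)=\|\rho^2z(t)\|_2,$$
for either of the following choices of $\chi$.

- **Band case.** Here $\chi$ is the symbol of $\Delta_m$. The symbol of $Z$ is supported in $\{\mu/4\le|\xi|\le4\mu\}$. We put $\mathcal N=\|\rho r\|_2^2$.
- **High-pass case.** Here $\chi$ is the symbol of $I-S_{m-2}$. The symbol of $Z$ vanishes for $|\xi|\le\mu/8$ and equals $1$ for $|\xi|\ge\mu$. We put $\mathcal N=\|\rho r\|_4\|\rho w\|_4$. In this case we assume that $d=3$, $s>\frac34$ and $u$ is suitable.

**Proposition 5.** *For all sufficiently large $m$, in both cases,*
$$\frac12\frac d{dt}E^2+c\|\rho^2z\|_{H^s}^2+c\mu^{2s}E^2\le C|A|E^2+C_mE\,\mathcal N \tag{3.2}$$
*in the sense of distributions. Consequently*
$$E(t)\le Ce^{-c\mu^{2s}(t-t_1)}E(t_1)+C_m\int_{t_1}^t\mathcal N\,d\tau\qquad\text{for all }t\in(t_1,t_0]. \tag{3.3}$$
*This holds for every $t_1\in[(t_0-1)_+,t_0)$ in the band case, and for almost every such $t_1$ in the high-pass case.*

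*Proof.* **The equation for $z$.** Let $k$ be a Schwartz function and $k_t(y)=k(M(t)^{-1}y)$. Then $\partial_tk_t=-Ay\cdot\nabla k_t$. Since $\ell(x)-A(x-y)=\ell(y)$, we have
$$(\partial_t+\ell\cdot\nabla)(k_t*f)=k_t*\partial_tf+\int\ell(y)\cdot\nabla k_t(x-y)f(y)\,dy=k_t*(\partial_tf+\ell\cdot\nabla f).$$
In both cases either $Z$ or $I-Z$ is such a convolution. Hence $Z$ commutes with $\partial_t+\ell\cdot\nabla$. Moreover $Z$ annihilates polynomials, so $Zr=z$.

Write $u\cdot\nabla u=\ell\cdot\nabla u+Ar+\operatorname{div}(r\otimes r)$ and apply $Z$ to (1.1):
$$\partial_tz+\ell\cdot\nabla z+\Lambda^{2s}z+\nabla Z\pi=-Az-Z\operatorname{div}(r\otimes r). \tag{3.4}$$
Take the divergence and use $\operatorname{div}(\ell\cdot\nabla z)=\operatorname{div}(Az)$. All Fourier supports avoid the origin, so $Z\pi=\pi_1+\pi_2$, where
$$\pi_1=2(-\Delta)^{-1}\operatorname{div}(Az),\qquad\pi_2=(-\Delta)^{-1}\operatorname{div}\operatorname{div}Z(r\otimes r).$$
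Since $z=(I-S_0)z$, Lemma 3(a) gives
$$\|\rho^2\nabla\pi_1\|_2\le C|A|E. \tag{3.5}$$

**Band case.** Here $z\in W^{1,\infty}_tH^k_x$ for every $k$, so we may multiply (3.4) by $\rho^4z$ and integrate. By Lemma 3(b),
$$\big\|\rho^2\big(\nabla\pi_2+Z\operatorname{div}(r\otimes r)\big)\big\|_2\le C_m\|\rho^2\,r\otimes r\|_1\le C_m\mathcal N .$$
Together with (3.1), (3.5) and Lemma 3(c), this proves (3.2).

**High-pass case.** Let $U=(I-Z)u$ and $\Pi=(I-Z)\pi$. Then $U,\partial_tU,\Pi\in L^\infty_tH^k_x$ for every $k$. Put
$$f=-(\partial_tU+u\cdot\nabla U+\Lambda^{2s}U+\nabla\Pi)\in L^\infty_tL^2_x .$$
Write $D_t=\partial_t+u\cdot\nabla$. Testing (1.1) with $\phi U$, and using the definition of $f$, we obtain
$$\frac d{dt}\int\phi\,u\cdot U+\langle\Lambda^{2s}u,\phi U\rangle+\langle\Lambda^{2s}U,\phi u\rangle=\int\Big(u\cdot U\,D_t\phi+(\pi U+\Pi u)\cdot\nabla\phi-\phi f\cdot u\Big).$$
The definition of $f$ also gives
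$$\frac12\frac d{dt}\int\phi|U|^2+\langle\Lambda^{2s}U,\phi U\rangle=\int\Big(\frac12|U|^2D_t\phi+\Pi\,U\cdot\nabla\phi-\phi f\cdot U\Big).$$
Subtract the first identity from (1.2) and add the second. Since $z=u-U$,
$$\frac12\frac d{dt}\int\phi|z|^2+\langle\Lambda^{2s}z,\phi z\rangle\le\int\Big(\frac12|z|^2D_t\phi+(\pi_1+\pi_2)\,z\cdot\nabla\phi+\phi f\cdot z\Big). \tag{3.6}$$
We have $u,z\in L^\infty_tL^2_x\cap L^2_tH^s_x$, $H^s\subset L^4$ and $Z\pi\in L^1_tL^2_x$. So by approximation we may take $\phi=\rho^4$.

By (1.1) and (3.4),
$$f=D_tz+\Lambda^{2s}z+\nabla Z\pi=r\cdot\nabla z-Az-Z\operatorname{div}(r\otimes r),$$
with transport terms understood in divergence form.

Let $g=v-\ell=S_0r$, so that $r=g+w$, and let $B=r\otimes r-g\otimes g$. The Fourier supports of $v$ and $g\otimes g$ lie in $\{|\xi|\le4\}$. Hence $z=Zw$ and $Z(r\otimes r)=ZB$. Since $\operatorname{div}B=r\cdot\nabla w+w\cdot\nabla g$, we find
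$$f+Az=-r\cdot\nabla(I-Z)w-w\cdot\nabla g+(I-Z)\operatorname{div}B .$$
Lemma 3 gives
$$\|\rho g\|_4+\|\rho\nabla g\|_4\le C\|\rho r\|_4,\qquad\|\rho z\|_4\le C\|\rho w\|_4,\qquad\|\rho\nabla(I-Z)w\|_4\le C_m\|\rho w\|_4 .$$
In particular $\|\rho^2B\|_2\le C\mathcal N$. By Hölder's inequality and Lemma 3 again,
$$\|\rho^2(f+Az)\|_2+\|\rho^2\pi_2\|_2+\big\|\rho^2|r||z|\big\|_2\le C_m\mathcal N .$$

In (3.6) we now use $|D_t\rho^4|\le C(|A|+|r|)\rho^4$, which follows from (3.1). We integrate the $\pi_1$ term by parts and use (3.5). The right side of (3.6) is then at most $C|A|E^2+C_mE\mathcal N$, and Lemma 3(c) gives (3.2).

**Proof of (3.3).** Apply Gronwall's lemma, using $\int|A|\le\frac12$. In the band case $E$ is continuous. In the high-pass case we first get (3.3) for almost all $t_1<t$. It extends to every $t\in(t_1,t_0]$ because $\rho^2z$ is weakly continuous in $L^2$. ∎

## 4. Proof of Theorem 1

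Take $N=d$. For $\kappa\ge0$ put
$$\theta_k(t)=\kappa\,(\delta_k/t)^3,\qquad I_k=2^{k\gamma}\iint_\Omega(a_k-\theta_k)_+ .$$

**Proposition 6.** *If $\kappa>0$, then $\sum_kI_k\le C_\kappa\mathcal D$. If $\kappa=0$, then $\sum_kI_k\le C(\|u_0\|_{\dot B^{2s-1}_{1,1}}+\mathcal D)$.*

*Proof.* **Step 1: a pointwise inequality.** In the band case of Section 3 we have $z(t_0)=\Delta_mu(t_0)$ and $z=Z\sum_{|l|\le2}\Delta_{m+l}u$. By Lemma 3(b),
$$|\Delta_mu(x_0,t_0)|\le C\mu^{d/2}E(t_0),\qquad E(t_1)\le C\mu^{d/2}\sum_{|l|\le2}\|\rho^2\Delta_{m+l}u(t_1)\|_1 .$$
Insert these in (3.3), with $t_1=(t_0-1)_+$, and rescale. Write
$$k=j+m,\qquad t'=(t-\delta_j)_+,\qquad x'=X_j(t';x,t).$$
Whenever $\mathcal A_j(x,t)\le\frac12$, we obtain
$$a_k(x,t)\le C\mu^de^{-c\mu^{2s}(t-t')/\delta_j}\sum_{|l|\le2}(\Phi_j*a_{k+l})(x',t')+C_m[R_j^{(2)}]_j(x,t). \tag{4.1}$$
For $t\ge\delta_j$ the coefficient of the sum is $\eta:=C\mu^de^{-c\mu^{2s}}$. It tends to $0$ as $m\to\infty$.

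**Step 2: integration.** We claim that, for large $m$,
$$I_k\le C\eta\sum_{|l|\le2}I_{k+l}+e_k, \tag{4.2}$$
where $e_k\ge0$ and
$$\sum_ke_k\le C_{m,\kappa}\mathcal D\quad\text{if }\kappa>0,\qquad\sum_ke_k\le C_m\big(\|u_0\|_{\dot B^{2s-1}_{1,1}}+\mathcal D\big)\quad\text{if }\kappa=0.$$

First let $\kappa>0$. We split $\Omega$ into three parts.

- Where $\mathcal A_j>\frac14$, we use $a_k\le\mathbf 1_{\{\mathcal A_j>1/4\}}+a_k^2$.
- Where $t<2\delta_j$, we use $(a_k-\theta_k)_+\le a_k^2/\theta_k\le C_{m,\kappa}a_k^2$.
- Elsewhere $t'\ge t/2$, so $\sum_{|l|\le2}\theta_{k+l}(t')\le C\theta_k(t)$. For small $\eta$, (4.1) then gives
$$(a_k-\theta_k)_+(x,t)\le\eta\sum_{|l|\le2}\big(\Phi_j*(a_{k+l}-\theta_{k+l})_+\big)(x',t')+C_m[R_j^{(2)}]_j(x,t).$$

The map $(x,t)\mapsto(x',t')$ is injective and measure preserving on $\{t\ge\delta_j\}$, and $\int\Phi_j=1$. Integrating, and using (2.2) and Lemma 4, proves the claim.

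Now let $\kappa=0$. We treat $\{\mathcal A_j>\frac14\}$ as before and use (4.1) everywhere else. The only new contribution comes from $t<\delta_j$, where $t'=0$. It is at most
$$C_m2^{k\gamma}\delta_j\sum_{|l|\le2}\|a_{k+l}(0)\|_1\le C_m\sum_{|l|\le2}2^{(k+l)\alpha}\|\Delta_{k+l}u_0\|_1 .$$
Summing in $k$ proves the claim in this case too.

**Step 3: absorption.** We first check that $I_k\le C'2^{6|k|}$ for some finite $C'$, which may depend on $u$, $T$ and $\kappa$. For $\kappa>0$ this follows from $(a_k-\theta_k)_+\le a_k^2/\theta_k(T)$ and Lemma 4. For $\kappa=0$ we may assume $u_0\in\dot B^{2s-1}_{1,1}$. The bound then follows from Duhamel's formula, which gives
$$\|\Delta_ku(t)\|_1\le\|\Delta_ku_0\|_1+C2^kT\|u\|_{L^\infty_tL^2_x}^2 .$$

Thus $\sum_k2^{-7|k-k_0|}I_k<\infty$ for each $k_0$. Multiply (4.2) by $2^{-7|k-k_0|}$ and sum in $k$. Fix $m$, depending only on $d$ and $s$, so large that the term containing $\eta$ is at most half of the left side. Then
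$$I_{k_0}\le2\sum_k2^{-7|k-k_0|}e_k .$$
Summing in $k_0$ completes the proof. ∎

*Proof of Theorem 1.* Put
$$F=\sum_j2^{j\gamma}\big(\bar a_j^2+(\bar a_j-\theta_j)_+\big).$$
By Jensen's inequality and Lemma 4, $\iint F\le C\mathcal D+\sum_jI_j$.

The assumption $\sigma\le4s-1$ means $\beta\le\gamma$, and $\gamma<6s$. For $2^j\le\lambda$ use (2.4). For $2^j>\lambda$ use (2.3) and $\bar a_j\le(\bar a_j-\theta_j)_++\theta_j$. For every $\lambda>0$ this gives
$$G\le C\Big(\lambda^{\beta-\gamma/2}F^{1/2}+\lambda^{\beta-\gamma}F+\kappa\,\lambda^{\beta-6s}t^{-3}\Big), \tag{4.3}$$
with $C$ independent of $\kappa$.

For (i), let $\kappa>0$ and choose $\lambda^\gamma=F+t^{-\gamma/2s}$. By (4.3) and Young's inequality,
$$G^p\le C\big(F+t^{-\gamma/2s}\big)^{1-p/2}F^{p/2}+C\kappa^pt^{-\gamma/2s}\le C_\kappa F+C\kappa^pt^{-\gamma/2s}.$$
Since $\kappa$ is arbitrary, Proposition 6 gives (1.4) with $G$ in place of $|\partial^\sigma u|$. As $p\ge1$, it follows that $G\in L^1_{\rm loc}(\Omega)$. The series $\sum_j\partial^\sigma\Delta_ju$ therefore converges in $L^1_{\rm loc}$. Its sum is the distribution $\partial^\sigma u$, so $|\partial^\sigma u|\le G$.

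For (ii), take $\kappa=0$. Then $\sum_jI_j=\int_0^T\|u\|_{\dot B^{4s-1}_{1,1}}dt$, because $\gamma-\alpha=4s-1$. Choosing $\lambda^\gamma=F$ in (4.3) gives $G^p\le CF$. Now (1.5) follows from Proposition 6. ∎

## 5. Proof of Theorem 2

Let $d=3$ and $\frac34<s\le1$, and let $u$ be suitable. Fix $N\ge3$ with $4N>2\beta+2$. Define
$$\mathcal R_j=[R_j^{(4)}]_j,\qquad\mathcal Y_j=[W_j]_j,\qquad W_j(x,t)=2^{-2j\alpha}\big\|\rho_0(y)\,(u-v_j)(x+2^{-j}y,t)\big\|_{L^4_y}^2 .$$
Since $I-S_j$ annihilates affine functions, Lemma 3(a) gives $\mathcal Y_j\le C\mathcal R_j$.

The next lemma is one step of a Campanato-type iteration.

**Lemma 7.** *There are $m\in\mathbb N$ and $\varepsilon_1>0$ with the following property. Suppose that $t_0>\delta_j$, and that $\mathcal A_j\le\frac12$ and $\mathcal R_j\le\varepsilon_1$ at $(x_0,t_0)$. Then, at $(x_0,t_0)$,*
$$\sum_{j+m<k\le j+2m}|\partial^\sigma\Delta_ku|\le C_m2^{j\beta}\mathcal Y_j^{1/2}, \tag{5.1}$$
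$$\mathcal A_{j+m}\le\mathcal A_j+C_m\mathcal R_j^{1/2}, \tag{5.2}$$
$$\mathcal Y_{j+m}\le\tfrac14\,2^{-2m\beta}\,\mathcal Y_j, \tag{5.3}$$
$$\mathcal R_{j+m}\le\tfrac12\mathcal R_j+C_m\mathcal Y_j. \tag{5.4}$$

*Proof.* By scaling, assume $j=0$. We use the high-pass case of Section 3. We choose $m$ large first, and then $\varepsilon_1$ small depending on $m$. Note that
$$\mathcal R_0=\int_{t_0-1}^{t_0}\|\rho r\|_4^2\,dt,\qquad\mathcal Y_0=\int_{t_0-1}^{t_0}\|\rho w\|_4^2\,dt,\qquad\int_{t_0-1}^{t_0}\mathcal N\,dt\le(\mathcal R_0\mathcal Y_0)^{1/2}.$$

**High frequencies.** We have $E\le\|\rho\|_4\|\rho z\|_4\le C\|\rho w\|_4$. So there is $t_1\in(t_0-1,t_0-\frac34)$ for which (3.3) holds and $E(t_1)^2\le C\mathcal Y_0$. Apply (3.3). Then integrate (3.2), starting from a generic time in $(t_0-\frac12,t_0-\frac14)$. Since $H^s\subset L^4$,
$$\sup_{[t_0-1/2,\,t_0]}E^2+\int_{t_0-1/4}^{t_0}\|\rho^2z\|_4^2\,dt\le\big(Ce^{-c\mu^{2s}}+C_m\mathcal R_0\big)\mathcal Y_0. \tag{5.5}$$
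For $k>m$ we have $\Delta_ku=\Delta_kz$. If also $k\le2m$, Lemma 3(b) gives $|\partial^\sigma\Delta_ku(x_0,t_0)|\le C_mE(t_0)$. This proves (5.1).

**The new trajectory.** Let $X'(t)=X_m(t;x_0,t_0)$ and $h=X'-X$. Since $S_mu=\ell+S_mr$,
$$\dot h=Ah+(S_mr)(X'),\qquad h(t_0)=0,\qquad\nabla S_mu(X')=A+(\nabla S_mr)(X').$$
As long as $|h|\le1$, Lemma 3(b) gives
$$|S_mr(X')|+|\nabla S_mr(X')|\le C_m\|\rho r\|_4 .$$
By Gronwall's lemma and continuity, $|h|\le C_m\mathcal R_0^{1/2}<1$ on $[t_0-1,t_0]$ if $\varepsilon_1$ is small. Integrating $|\nabla S_mu(X')|$ in time proves (5.2).

**The new weight.** Put $\rho'=\rho_0(\mu(x-X'))$. Since $|h|\le1$,
$$\rho'\le C\rho^2\quad\text{if }|x-X'|\le1,\qquad\rho'\le C\mu^{-2N}\rho\quad\text{if }|x-X'|>1. \tag{5.6}$$
Let $\mathsf Tf$ denote the first-order Taylor polynomial of $f$ at $X'(t)$. Changing variables in the definitions of $\mathcal Y_m$ and $\mathcal R_m$ produces the factor $\mu^{2s-2\alpha+3/2}\le\mu^2$. As $\delta_m\le\frac14$,
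$$\mathcal Y_m\le\mu^2\int_{t_0-1/4}^{t_0}\|\rho'(I-S_m)u\|_4^2\,dt,\qquad\mathcal R_m\le\mu^2\int_{t_0-1/4}^{t_0}\|\rho'(u-\mathsf TS_mu)\|_4^2\,dt. \tag{5.7}$$

**Proof of (5.3).** We have $(I-S_m)u=(I-S_m)z=(I-S_m)w$. By (5.6) and Lemma 3(a),
$$\|\rho'(I-S_m)u\|_4\le C\|\rho^2z\|_4+C\mu^{-2N}\|\rho w\|_4 .$$
With (5.5) and (5.7), this gives
$$\mathcal Y_m\le\big(C\mu^2e^{-c\mu^{2s}}+C\mu^{2-4N}+C_m\varepsilon_1\big)\mathcal Y_0 .$$
Since $4N>2\beta+2$, the bracket is at most $\frac14\mu^{-2\beta}$ for large $m$ and small $\varepsilon_1$.

**Proof of (5.4).** Recall that $g=S_0r$. We have $u=\ell+g+w$ and $S_mu=\ell+g+S_mw$. Hence
$$u-\mathsf TS_mu=(g-\mathsf Tg)+(w-\mathsf TS_mw).$$
By (5.6) and Lemma 3(b), $\|\rho'(w-\mathsf TS_mw)\|_4\le C_m\|\rho w\|_4$.

For $|x-X'|\le1$, Taylor's formula and Lemma 3(b) give $|g-\mathsf Tg|\le C|x-X'|^2\|\rho r\|_4$. For $|x-X'|>1$ we use (5.6) and $\|\rho(g-\mathsf Tg)\|_4\le C\|\rho r\|_4$. Together these give
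$$\|\rho'(g-\mathsf Tg)\|_4\le C\big(\mu^{-11/4}+\mu^{-2N}\big)\|\rho r\|_4 .$$
By (5.7), $\mathcal R_m\le C\mu^{-7/2}\mathcal R_0+C_m\mathcal Y_0$. This is (5.4) for large $m$. ∎

From now on $m$ is fixed, and constants may depend on it. Iterating Lemma 7 gives a regularity criterion that involves neither the pressure nor the local dissipation.

**Proposition 8.** *There is $\varepsilon\in(0,1)$ with the following property. If $t>\delta_J$, $\mathcal A_J(x,t)<\frac13$ and $\mathcal R_J(x,t)<\varepsilon$, then*
$$\sum_{k>J+(i+1)m}|\partial^\sigma\Delta_ku(x,t)|\le C2^{-i}\,2^{J\beta}\,\mathcal R_J(x,t)^{1/2}\qquad\text{for all integers }i\ge0. \tag{5.8}$$
*Moreover, $\partial^\sigma u(\cdot,t)$ is a continuous function near $x$, and $|\partial^\sigma u(x,t)|\le G(x,t)$.*

*Proof.* Suppose that the hypotheses of Lemma 7 hold at the levels $J,J+m,\dots,J+(i-1)m$. Then (5.3), (5.4) and (5.2), in this order, give
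$$\mathcal Y_{J+im}\le C4^{-i}2^{-2im\beta}\mathcal R_J,\qquad\mathcal R_{J+im}\le C2^{-i}\mathcal R_J,\qquad\mathcal A_{J+im}\le\tfrac13+C\mathcal R_J^{1/2},$$
with $C$ independent of $i$. If $\varepsilon$ is small, the hypotheses therefore hold at level $J+im$ as well. By induction they hold for all $i$. Summing (5.1) gives (5.8).

For fixed $t$, the functions $\mathcal A_J$ and $\mathcal R_J$ are continuous in $x$. This follows from dominated convergence, since $u\in L^2_tL^4_x$. So the hypotheses, and hence (5.8), hold in a spatial neighbourhood of $x$. The sum over $k\le J+m$ converges uniformly on $\mathbb R^3$ by Bernstein's inequality. Thus $\sum_k\partial^\sigma\Delta_ku(\cdot,t)$ converges uniformly near $x$, and its sum is $\partial^\sigma u(\cdot,t)$. ∎

*Proof of Theorem 2.* Put
$$F=\sum_j2^{j\gamma}\Big(\bar a_j^2+\mathcal R_j+\mathbf 1_{\{\mathcal A_j>1/4\}}\Big).$$
By Lemma 4 and (2.2), $\iint F\le C\mathcal D$. In particular $F$ is finite almost everywhere.

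Fix a point $(x,t)$ where $F<\infty$. Let $J$ be the least integer such that $\delta_J<t$ and $F(x,t)<\varepsilon2^{J\gamma}$. At this point
$$\mathcal A_J\le\tfrac14,\qquad\mathcal R_J\le2^{-J\gamma}F<\varepsilon,\qquad2^{J\gamma}\le C\big(F+t^{-\gamma/2s}\big),$$
where the last bound follows from the minimality of $J$.

Proposition 8 applies. It gives the continuity assertion and $|\partial^\sigma u|\le G$. Combining (5.8) for $i=0$ with (2.4) for $\lambda=2^{J+m}$, we get
$$G\le C2^{J(\beta-\gamma/2)}F^{1/2}.$$
Since $0<p<2$, Young's inequality gives, for every $\kappa>0$,
$$|\partial^\sigma u|^p\le C\big(F+t^{-\gamma/2s}\big)^{1-p/2}F^{p/2}\le\kappa\,t^{-(3-1/s)}+C_\kappa F .$$
Integrating proves (1.4). ∎
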